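\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\Gm{{\mathbb G}_m}
\def\cO{{\mathcal O}}
\def\sS{{\mathsf S}}
\def\xn{X^{[n]}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\lra{\longrightarrow}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Hochschild cohomology of Hilbert schemes]
{The Gerstenhaber algebra of Hilbert schemes of points on surfaces}
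\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex surface. The Hochschild
cohomology of the Hilbert scheme $X^{[n]}$ is known as a graded
vector space. We compute its cup product and its Gerstenhaber
bracket, for all $X$ and $n$, in terms of polyvector fields on $X$
twisted by powers of the canonical bundle. The proof uses the
derived McKay correspondence, an algebra of twisted sectors in which
every point carries its own power of the Serre functor, and
Kontsevich's theorem for the bundle of nonzero $2$-forms on $X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective surface over $\CC$ with
canonical bundle $\omega$. The Hochschild cohomology $\HH^*(\xn)$ of
its Hilbert scheme of $n$ points has a cup product and a bracket of
degree $-1$. By a theorem of Kontsevich, this Gerstenhaber algebra is
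isomorphic to $\bigoplus H^q(\xn,\wedge^pT)$ with the wedge product
and the Schouten bracket. Put
\[
P_a=\bigoplus_{p,q}H^q(X,\wedge^pT_X\otimes\omega^a),\qquad a\in\ZZ,
\]
with the summand $(p,q)$ in degree $p+q-2a$. Belmans, Fu and Krug
\cite{BFK} found an isomorphism of graded vector spaces
\begin{equation}\label{additive}
\bigoplus_{n\ge0}\HH^*(\xn)\,t^n\cong
\Sym\Big(\bigoplus_{i\ge1}P_{1-i}\,t^i\Big).
\end{equation}
It does not describe the product or the bracket. Here we determine
both.

\smallskip
The problem belongs to two circles of questions. One is the
multiplicative McKay correspondence. If $\omega$ is trivial, then
$\HH^*(\xn)$ is the ordinary cohomology ring. That ring was computed
by Lehn and Sorger \cite{LS} and identified with an orbifold
cohomology ring by Fantechi and G\"ottsche \cite{FG}. For other
surfaces one needs the Hochschild cohomology ring of the stack
$[X^n/S_n]$. For a global quotient, Negron and Schedler \cite{NS}
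described an associated graded ring, and C\u{a}ld\u{a}raru and Huang
\cite{CH} proposed a conjectural model of the ring itself.

\smallskip
The other is deformation theory. The bracket carries the first
obstructions to deforming the derived category. Already
$\HH^2(\xn)$ has a summand $H^0(X,\omega^{-1})\subset P_{-1}$ which
does not come from $\HH^*(X)$; it reflects the deformations of $\xn$
studied by Hitchin \cite{Hi}. Thus one wants to know how the
summands $P_{1-i}$ with $i\ge2$ interact.

\smallskip
Our method is as follows. When $\omega$ is trivial, every twisted
sector of $[X^n/S_n]$ is generated by a product of classes attached
to transpositions. Kaufmann \cite{Ka} showed how such generators
control an algebra of this kind. In general the generators do not
exist, since they would be nowhere vanishing sections of
$\omega^{-1}$. We recover them by twisting each factor of $X^n$ by
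its own power of $\omega$. Serre duality and the braid group action
on factorizations then force all products. For the bracket we repeat
the calculation on the bundle of nonzero top forms. That space has a
volume form, so its bracket can be read off from products of
divergence-free classes.

\smallskip
To state the result, note that $P=\bigoplus P_a$ is a graded
commutative algebra. Projection to
$H^2(\wedge^2T_X\otimes\omega^2)=H^2(\omega)$ defines a trace
$\int\colon P_2\to\CC$, which makes $P_a$ dual to $P_{2-a}$. Let
$e\in P_2$ be the class of degree $0$ with $\int e=c_2(X)$. For
$g\in S_n$ set
\[
F(g)=\bigotimes_{c}P_{1-|c|},\qquad
F_n=\Big(\bigoplus_{g\in S_n}F(g)\Big)^{S_n},
\]
where $c$ runs over the cycles of $g$, fixed points included. Then
$F_n$ is the coefficient of $t^n$ on the right of (\ref{additive}).
An orbit $O$ of $\langle g,h\rangle$ on $\{1,\ldots,n\}$ has a genus
$\kappa(O)\ge0$, given by
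\[
2\kappa(O)=|O|+2-n_g-n_h-n_{gh},
\]
where $n_g,n_h,n_{gh}$ count the cycles in $O$. For
$x=\bigotimes\alpha_c\in F(g)$ and $y=\bigotimes\beta_{c'}\in F(h)$,
define $x*y\in F(gh)$ by requiring
\begin{equation}\label{star}
\Big\langle x*y,\bigotimes\zeta_{c''}\Big\rangle
=\pm\prod_O\int e^{\kappa(O)}\prod_{c\subset O}\alpha_c
\prod_{c'\subset O}\beta_{c'}\prod_{c''\subset O}\zeta_{c''}
\end{equation}
for all $\zeta_{c''}\in P_{1+|c''|}$. The pairing on the left is the
tensor product of the pairings $\int\xi\zeta$, and $\pm$ is the
Koszul sign. This is the rule of \cite{LS}, applied to $P$.

\smallskip
Next let $Y\to X$ be the bundle of nonzero $2$-forms, and let
$\wt P=\bigoplus H^q(Y,\wedge^pT_Y)$. The Euler vector field $\eps$
makes $\wt P$ an algebra over $R=\CC[\eps]/(\eps^2)$, with $\eps$ of
degree $1$. For $a\ne1$, every $\alpha\in P_a$ has a unique
divergence-free lift $\wt\alpha\in\wt P$. Formula (\ref{star}) makes
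sense for $\wt P$ over $R$ (see \S\ref{model}). It gives an
$R$-module $\wt F_n$ with a product, such that $\wt F_n/\eps=F_n$.
Lifting each tensor factor defines a linear section $x\mapsto\wt x$.

\begin{theorem}\label{main}
For every $X$ and $n$ there is a graded isomorphism
$\HH^*(\xn)\cong F_n$ under which
\begin{enumerate}
\item the cup product is $*$;
\item the Gerstenhaber bracket is determined by the identity
\[
\wt x*\wt y=\wt{x*y}-(-1)^{|x|}\,\eps\,\wt{[x,y]}
\quad\text{in }\wt F_n.
\]
\end{enumerate}
\end{theorem}

We also compute the cup product with coefficients in the powers
$\omega_{\xn}^k$, as long as the exponent $k=1$ does not occur.

\smallskip
Section 2 compares polyvector fields with Hochschild classes and sets
up the model $\wt F_n$. Section 3 constructs the classes attached to
transpositions. The cup product is computed in Section 4 and the
bracket in Section 5. Section 6 gives generators and examples.

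\section{Preliminaries on Hochschild cohomology}

\subsection{Kontsevich's theorem}
For a smooth variety $Z$, write $\cO_\Delta$ for the structure sheaf
of the diagonal and $\HT^*(Z)=\bigoplus H^q(Z,\wedge^pT_Z)$. Let
\[
\Phi\colon\HT^*(Z)\to\HH^*(Z),\qquad
\Psi\colon\HH_*(Z)\to\bigoplus H^q(Z,\Omega^p_Z)
\]
be the Hochschild--Kostant--Rosenberg (HKR) isomorphisms, the first
preceded by contraction with $\td_Z^{1/2}$ and the second followed
by multiplication with it.

\begin{theorem}[\cite{Ko, CV, CRV}]\label{duflo}
For any smooth complex variety $Z$, not necessarily proper, $\Phi$ is
an isomorphism of Gerstenhaber algebras, and $\Psi$ turns cap
product with $\Phi(\xi)$ into contraction with $\xi$.
\end{theorem}

The HKR map sends the Connes operator $B$ to the de Rham differential
$d$. So does $\Psi$, because the Todd class is closed.

We shall use the following restriction map several times. Let
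$\pi\colon Z'\to Z$ be a torus bundle, equivariant for a finite
group. Let $K$ be a line bundle on the graph of a group element in
$Z\times Z$, and let $K'$ be its pull-back to the graph in
$Z'\times Z'$. For $x\colon\cO_\Delta\to K'[m]$, define $\rho(x)$ as
the composite
\begin{equation}\label{rho}
\cO_{\Delta_Z}\lra(\pi\times\pi)_*\cO_{\Delta_{Z'}}\lra
(\pi\times\pi)_*K'[m]=K\otimes\pi_*\cO_{Z'}[m].
\end{equation}
The second arrow is linear over $\pi_*\cO_{Z'}$ on both sides, so it
is multiplication by $\rho(x)$. Hence $\rho$ respects convolution
products. It is transitive in $\pi$, and it commutes with
conjugation by group elements and by line bundles on $Z$.

\subsection{The bundle of top forms}
Let $V$ be a connected smooth projective variety of even dimension
$N$. Its Hochschild--Serre algebra \cite{Or, BFK} is the sum of the
spaces
\[
\HS_a(V)=\Hom^*_{V\times V}(\cO_\Delta,\Delta_*\omega_V^a[aN]).
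\]
Let $P_a(V)=\bigoplus H^q(\wedge^pT_V\otimes\omega_V^a)$, graded by
$p+q-aN$. The definition of $\Phi$ makes sense with coefficients and
gives graded bijections $\Phi\colon P_a(V)\to\HS_a(V)$.

Let $\pi\colon Y(V)=\operatorname{Spec}_V\bigoplus_{a\in\ZZ}\omega_V^a\to V$,
where the functions in $\omega_V^a$ have weight $a$. A local
generator $dx$ of $\omega_V$ defines a fibre coordinate $s$. Then
\[
\eps=s\,\partial_s,\qquad \vartheta=s^{-1}dx,\qquad\Omega=d\vartheta
\]
are globally defined. The form $\Omega$ is a volume form of weight
$-1$, and $\iota_\eps\Omega=-\vartheta$. Define the divergence of a
polyvector field by $\iota_{\dv\xi}\Omega=d\,\iota_\xi\Omega$. It
generates the Schouten bracket, whose sign we fix by
\[
[\xi,\zeta]=(-1)^{|\xi|}\big(\dv(\xi\zeta)-(\dv\xi)\zeta
-(-1)^{|\xi|}\xi\dv\zeta\big).
\]
Let $\wt P_a(V)$ be the part of weight $a$ of $\HT^*(Y(V))$, graded
by $p+q-aN$. Projection of tangent vectors gives an algebra map
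$r\colon\wt P(V)\to P(V)$, which preserves brackets in weight $0$.

\begin{proposition}\label{lift}
{\rm(i)} For $a\ne1$, the $R$-module $\wt P_a(V)$ is free, $r$
identifies $\wt P_a(V)/\eps$ with $P_a(V)$, and every
$\xi\in P_a(V)$ has a unique lift $\wt\xi$ with $\dv\wt\xi=0$.

{\rm(ii)} For $\xi,\zeta\in P_0(V)$ we have
$\wt\xi\,\wt\zeta=\wt{\xi\zeta}-(-1)^{|\xi|}\eps\,\wt{[\xi,\zeta]}$.

{\rm(iii)} The map $\Phi\colon P(V)\to\HS(V)$ is multiplicative on
the subalgebra generated by the $P_a(V)$ with $a\neq1$.
\end{proposition}

\begin{proof}
On $Y(V)$ there are exact sequences
\[
0\lra\pi^*\wedge^{p-1}T_V\xrightarrow{\ \eps\wedge\ }\wedge^pT_{Y(V)}
\lra\pi^*\wedge^pT_V\lra0.
\]
If $\eta$ has weight $a$, then $\iota_\eta\Omega$ has weight $a-1$,
and Cartan's formula gives
\[
\dv(\eps\eta)+\eps\dv\eta=(a-1)\eta.
\]
So for $a\ne1$ the map $\xi\mapsto\wt\xi=\dv(\eps\wedge\xi)/(a-1)$
splits the weight $a$ part of each sequence, as a sequence of sheaves
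of vector spaces on $V$. Every element of $\wt P_a(V)$ is therefore
uniquely $\wt\xi+\eps\wt\zeta$, and its divergence is
$(a-1)\wt\zeta$. This proves (i). For (ii), write $\wt\xi\,\wt\zeta$
in this form and apply $r\circ\dv$.

For (iii), consider the algebra map
$\rho\colon\HH^*(Y(V))\to\HS(V)$. By adjunction, it is
precomposition with the natural map of Hochschild complexes
$\pi^*L\Delta^*\cO_{\Delta_V}\to L\Delta^*\cO_{\Delta_{Y(V)}}$. Under
HKR this is the pull-back of forms. Also $\td_{Y(V)}=\pi^*\td_V$.
Hence $\rho\Phi=\Phi r$. By Theorem \ref{duflo} for $Y(V)$, the map
$\Phi$ is multiplicative on the image of $r$. Now use (i).
\end{proof}

\subsection{The model algebras}\label{model}
Take $V=X$ and $Y=Y(X)$. Define an $R$-linear trace of degree $0$ on
$\wt P_2$ by
\[
\int(\wt\xi+\eps\wt\zeta)=\int\xi+\eps\int\zeta.
\]
For $a\ne1$, the pairing $\wt P_a\times\wt P_{2-a}\to R$ is perfect,
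since it is perfect modulo $\eps$. Let
$C\in\wt P_0\otimes_R\wt P_2$ be the copairing. It is characterized
by
\begin{equation}\label{copair}
(\id\otimes\textstyle\int)\big(C\cdot(1\otimes\beta)\big)=\beta
\quad\text{for all }\beta\in\wt P_0.
\end{equation}
Over $R$ we define $e\in\wt P_2$ to be the image of $C$ under
multiplication. It has degree $0$. Modulo $\eps$ its trace is
$\sum(-1)^p\chi(\wedge^pT_X)=c_2(X)$, so it lifts the class $e$ of
the introduction. For dimension reasons, $P_{2\kappa}$ and
$\wt P_{2\kappa}$ vanish in degree $0$ when $\kappa\ge2$. In
particular $e^2=0$.

Put $\wt F(g)=\bigotimes_c\wt P_{1-|c|}$, with tensor products over
$R$, and $\wt F_n=(\bigoplus_g\wt F(g))^{S_n}$. We define $*$ on
these by (\ref{star}).

Finally, for $k\ne1$ put
\[
F^k(g)=\bigotimes_cP_{1+(k-1)|c|},\qquad
F^k_n=\Big(\bigoplus_gF^k(g)\Big)^{S_n}.
\]
The space $F^k(g)$ is dual to $F^{2-k}(g^{-1})$. Thus (\ref{star})
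also defines products $F_n^k\otimes F_n^l\to F_n^{k+l}$ when
$k,l,k+l\ne1$.

\section{The joining lemma}

For a finite set $J$, let $\Gamma_J=\ZZ^J\rtimes S_J$. Write $t_i$
for the standard generators of $\ZZ^J$, and let $\sS=\prod t_i$. The
group $\Gamma_J$ acts on $D^b(X^J)$, with $t_i$ acting as the tensor
product with $\mathrm{pr}_i^*\omega[2]$. The central element $\sS$
acts as the Serre functor. The kernel $K_\gamma$ of
$\gamma\in\Gamma_J$ is an even shift of a line bundle on the graph
of a permutation, and there are evident associative isomorphisms
$K_\gamma\circ K_\delta\cong K_{\gamma\delta}$. Convolution makes
\[
A^J=\bigoplus_{\gamma\in\Gamma_J}A^J_\gamma,\qquad
A^J_\gamma=\Hom^*(\cO_\Delta,K_\gamma),
\]
an associative algebra. We omit $J$ when it is understood.

The group $\Gamma_J$ acts on $A^J$ by conjugation, through algebra
automorphisms. For $x\in A_\gamma$ and any $y$,
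\begin{equation}\label{comm}
xy=(-1)^{|x||y|}\,\gamma(y)\,x.
\end{equation}
Indeed, $\gamma(y)x$ is the composite of $x$ with the convolution of
$\id_{K_\gamma}$ and $y$, so (\ref{comm}) is the interchange law.

For $J\subset J'$, the exterior product with $\cO_\Delta$ gives an
embedding of algebras $A^J\subset A^{J'}$. Its image is fixed by
$\Gamma_{J'\setminus J}$. If $J=\{i\}$, then $A^J=\HS(X)$. We write
$\HS_a$ for $\HS_a(X)$, and $\alpha^{(i)}$ for the class $\alpha$
placed in the factor $i$. By the K\"unneth formula,
$A_{t^a}=\bigotimes_i\HS_{a_i}$ for $a\in\ZZ^J$.

Let $\tr=\int\circ\,\Phi^{-1}$ on $\HS_2$, and use the same symbol
for its tensor power on $A_{\sS^2}$. The pairing
\begin{equation}\label{serre}
A_\gamma\times A_{\gamma^{-1}\sS^2}\lra\CC,\qquad(x,y)\mapsto\tr(xy),
\end{equation}
is perfect. To see this, identify $A_{\gamma^{-1}\sS^2}$ with
$\Hom^*(K_\gamma,K_{\sS^2})$. The Serre functor of $X^J\times X^J$
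sends $\cO_\Delta$ to $K_{\sS^2}$, and $A_{\sS^2}$ is one-dimensional
in degree $0$. So (\ref{serre}) is Serre duality, up to a nonzero
factor and signs.

\begin{lemma}\label{nu}
Conjugation $\nu$ by the Serre functor is the identity on $\HS_a$ for
$a\ne1$.
\end{lemma}

\begin{proof}
The map $\nu$ is given by tensoring with
$\omega\boxtimes\omega^{-1}$. Locally this bundle has a
trivialization extending the canonical one on the diagonal. Hence
$\nu$ is the identity on the local Ext sheaves, and the
local-to-global spectral sequence shows that it is unipotent. In
particular it preserves $\tr$. Let $\alpha\in\HS_a$ and
$\beta\in\HS_{2-a}$. Using (\ref{comm}) twice, we get
\[
\tr(\alpha\beta)=\tr\big(\nu^{2-a}(\alpha)\,\nu^a(\beta)\big)
=\tr\big(\nu^{2-2a}(\alpha)\,\beta\big).
\]
So $\nu^{2-2a}=\id$ on $\HS_a$. A unipotent operator of finite order
is the identity.
\end{proof}

We call $\tau=t_i^mt_j^{1-m}(i\,j)$, for $m\in\ZZ$, a \emph{decorated
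transposition} over $(i\,j)$. These elements form a single conjugacy
class.

\begin{lemma}[Joining lemma]\label{join}
Let $i\in J$, $j\notin J$ and $J'=J\cup\{j\}$. Let $\tau$ be a
decorated transposition over $(i\,j)$. Then $A^{J'}_\tau$ vanishes in
negative degrees and is one-dimensional in degree $0$. If $\theta$
spans that line, then for every $\gamma\in\Gamma_J$ the map
\[
A^J_\gamma\lra A^{J'}_{\gamma\tau},\qquad x\mapsto x\theta,
\]
is bijective.
\end{lemma}

\begin{proof}
Let $f\colon X^J\times X^J\times X\to X^{J'}\times X^{J'}$ be the
partial diagonal, and let $p$ be the projection from its source to
$X^J\times X^J$. The functor
$E\mapsto E\boxtimes\cO_\Delta=f_*p^*E$ has right adjoint $p_*f^!$.
Here $f^!$ is $f^*$ followed by the twist by $\omega^{-1}[-2]$ from
the last factor.

The graph of $(i\,j)$ is transversal to $f$, and $p$ maps their
intersection isomorphically onto the diagonal of $X^J$. On the
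intersection the coordinates $i$ and $j$ agree, so the twist by
$t_i^mt_j^{1-m}$ cancels $\omega^{-1}[-2]$. Thus
$p_*f^!K_\tau\cong\cO_\Delta$. The counit is a class
$\theta\in A^{J'}_\tau$ of degree $0$, and composition with it gives
bijections
\[
\Hom^*(E,\cO_\Delta)\lra\Hom^*(E\boxtimes\cO_\Delta,K_\tau).
\]
Take $E=K_{\gamma^{-1}}$ and convolve on the left with $K_\gamma$.
The resulting bijection is $x\mapsto x\theta$. The case $\gamma=1$
gives $A^{J'}_\tau\cong\HH^*(X^J)$, which proves the remaining
assertions.
\end{proof}

\begin{proposition}\label{theta}
One can choose nonzero classes $\theta_\tau\in A_\tau$ of degree $0$,
for all decorated transpositions $\tau$, with the following
properties.
\begin{enumerate}
\item If $\tau$ lies over $(i\,j)$, then
$\theta_\tau\in A^{\{i,j\}}$, and
$\gamma(\theta_\tau)=\theta_{\gamma\tau\gamma^{-1}}$ for all $\gamma$.
\item Write $\theta_m$ for the class of $\tau_m=t_1^mt_2^{1-m}(1\,2)$.
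Then $D=\theta_m\theta_{m+1}\in\HS_0\otimes\HS_2$ is independent of
$m$, and $(\id\otimes\tr)D=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $J=\{1,2\}$. We have
\[
t_1\tau_mt_1^{-1}=\tau_{m+1},\qquad
\tau_m\tau_{m'}=t_1^{1+m-m'}t_2^{1-m+m'}.
\]
Choose $\theta_0\ne0$ and put $\theta_m=t_1^m(\theta_0)$. By Lemma
\ref{nu}, both $t_1$ and $t_2$ fix $\HS_0\otimes\HS_2$. So $D$ is
independent of $m$.

By (\ref{serre}) there is a class $y$ of degree $0$ in the sector
$\tau_0^{-1}\sS^2=t_1^2\tau_{-1}$ with $\tr(\theta_0y)\ne0$. Lemma
\ref{join} and (\ref{comm}) give
$y=\alpha^{(1)}\theta_{-1}=\theta_1\alpha^{(1)}$ with
$\alpha\in\HS_2$. Hence $\tr(D\alpha^{(1)})\ne0$, and
$(\id\otimes\tr)D$ is a nonzero element of $\HH^0(X)=\CC$. After
rescaling $\theta_0$ it equals $1$.

The centralizer of $\tau_m$ is generated by $\tau_m$. This element
multiplies $\theta_m$ by a scalar $\lambda$ independent of $m$. Since
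$\tau_m^2=t_1t_2$ fixes $D\ne0$, we have $\lambda^4=1$. Moreover
\[
\tau_0(\theta_1)=t_2\tau_0(\theta_0)=t_1^{-1}\tau_0^3(\theta_0)
=\lambda^3\theta_{-1}.
\]
By (\ref{comm}),
$D=\theta_0\theta_1=\lambda^3\theta_{-1}\theta_0=\lambda^3D$.
Therefore $\lambda=1$.

For general $J$, the centralizer of $\tau_0$ is
$\langle\tau_0\rangle\times\Gamma_{J\setminus\{1,2\}}$, and it fixes
$\theta_0$. So we may define
$\theta_{\gamma\tau_0\gamma^{-1}}=\gamma(\theta_0)$.
\end{proof}

\section{The cup product}\label{cup}

Let $J=\{1,\ldots,n\}$. A \emph{word} is a product
$\Theta=\theta_{\tau^1}\cdots\theta_{\tau^\ell}$. Its \emph{orbits}
are those of the group generated by the underlying transpositions. By
(\ref{comm}) and Proposition \ref{theta}, a word is unchanged by the
Hurwitz moves $(\tau,\tau')\mapsto(\tau\tau'\tau^{-1},\tau)$ on
adjacent letters. We use the following theorem of Clebsch, Hurwitz
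and Kluitmann \cite{Kl}: two sequences of transpositions which both
generate $S_n$, and have the same length and product, are related by
Hurwitz moves.

\begin{lemma}\label{slide}
Let $\alpha\in\HS_w$ with $w\ne1$, and let $i,j$ lie in the same
orbit of a word $\Theta$. Then each of $\alpha^{(i)}\Theta$ and
$\Theta\alpha^{(i)}$ has the form $\alpha^{(j)}\Theta'$, where
$\Theta'$ is a word with the same underlying transpositions. If
$w=0$, one can take $\Theta'=\Theta$.
\end{lemma}

\begin{proof}
By (\ref{comm}),
$\alpha^{(i)}\theta_\tau=\theta_{t_i^w\tau t_i^{-w}}\,\alpha^{(i)}$.
So $\alpha^{(i)}$ passes any letter at the cost of changing its
decoration. If $\tau$ lies over $(i\,j)$, then (\ref{comm}) and
Lemma \ref{nu} also give
$\theta_\tau\alpha^{(i)}=\alpha^{(j)}\theta_\tau$. Apply these two
rules along a chain of transpositions from $i$ to $j$.
\end{proof}

For $\gamma=t^ag$ and a cycle $c$ of $g$, define the \emph{weight}
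\[
w(c)=1-|c|+\sum_{i\in c}a_i.
\]
We call $\gamma$ \emph{regular} if no cycle has weight $1$. For
$\gamma=\sS^kg$ the weights are $1+(k-1)|c|$, so $\gamma$ is regular
when $k\ne1$.

Suppose that all weights of $\gamma$ are zero. Then each minimal
factorization $g=\sigma_1\cdots\sigma_\ell$ into transpositions has a
unique decoration with product $\gamma$. Indeed, every decoration has
a product with zero weights. Raising the parameter of the $s$-th
letter changes that product by $t_ut_v^{-1}$, where $(u\,v)$ is the
conjugate of $\sigma_s$ by $\sigma_1\cdots\sigma_{s-1}$. In reverse
order these conjugates form another minimal factorization of $g$, and
hence a spanning tree of each cycle. So the elements $t_ut_v^{-1}$
form a basis of the lattice of vectors with sum zero on each cycle.

Let $\theta_\gamma$ be the corresponding word. By \cite{Kl}, applied
to each cycle, it does not depend on the factorization. Hence
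$\delta(\theta_\gamma)=\theta_{\delta\gamma\delta^{-1}}$ for all
$\delta$.

For regular $\gamma$, choose a point $i_c$ in each cycle and write
$\gamma=\prod_ct_{i_c}^{w(c)}\cdot\gamma^\circ$. All weights of
$\gamma^\circ$ are zero. Define
\[
I_\gamma\colon\bigotimes_c\HS_{w(c)}\lra A_\gamma,\qquad
\bigotimes\alpha_c\mapsto\prod_c\alpha_c^{(i_c)}\cdot\theta_{\gamma^\circ}.
\]

\begin{lemma}\label{sector}
The map $I_\gamma$ is bijective, independent of the points $i_c$, and
compatible with the action of $S_n$. The element $\sS$ acts trivially
on $A_\gamma$.
\end{lemma}

\begin{proof}
Factor each cycle $c$ into the transpositions $(i_c\,j)$, for
$j\in c\setminus\{i_c\}$. Each letter of $\theta_{\gamma^\circ}$ then
introduces a new index, and Lemma \ref{join} gives bijectivity.
Independence follows from Lemma \ref{slide} and the uniqueness of
decorations, and it implies equivariance. Finally, $\sS$ fixes every
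$\alpha_c^{(i_c)}$ and every letter.
\end{proof}

From now on we identify $P_a$ with $\HS_a$ by $\Phi$, for $a\ne1$. By
Proposition \ref{lift}(iii), this respects all products of such
classes.

\begin{proposition}\label{three}
Let $k+l+m=2$ with $k,l,m\ne1$, and let
\[
x=I_{\sS^kg}\big(\textstyle\bigotimes\alpha_c\big),\qquad
y=I_{\sS^lh}\big(\bigotimes\beta_{c'}\big),\qquad
z=I_{\sS^m(gh)^{-1}}\big(\bigotimes\zeta_{c''}\big).
\]
Then $\tr(xyz)$ is the right hand side of {\rm(\ref{star})}.
\end{proposition}

\begin{proof}
Factors belonging to different orbits of $\langle g,h\rangle$ commute
up to the Koszul sign, and the trace is a tensor product. So we may
assume that there is one orbit, of genus $\kappa$. The case $n=1$ is
clear, so let $n\ge2$. By Lemma \ref{slide},
\[
xyz=\Pi^{(1)}\Theta,\qquad
\Pi=\prod\alpha_c\prod\beta_{c'}\prod\zeta_{c''}.
\]
Here $\Theta$ is a word with one orbit and with trivial underlying
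permutation. Its length is $3n-n_g-n_h-n_{gh}=2n-2+2\kappa$. Each
letter has exponent sum $1$, and $xyz\in A_{\sS^2}$. Therefore
\[
\Theta\in\HS_{2\kappa}\otimes\HS_2^{\otimes(n-1)}.
\]
Put $b=(\id\otimes\tr^{\otimes(n-1)})\Theta$. This class has degree
$0$, and $\tr(xyz)=\tr(\Pi b)$. If $\kappa\ge2$, then $b=0=e^\kappa$.

Let $\kappa\le1$. After Hurwitz moves, the underlying sequence of
$\Theta$ consists of $2\kappa+2$ copies of $(1\,2)$, followed by two
copies of $(1\,j)$ for each $j=3,\ldots,n$. The factor $j$ has weight
$2$. So for $j\ge3$ the product of the two letters over $(1\,j)$ is
$D$, placed in the factors $1$ and $j$. Its partial trace is $1$. If
$\kappa=0$, the same applies to $j=2$, and $b=1$.

Let $\kappa=1$. We are left with
$\Pi^{(1)}\theta_{m_1}\theta_{m_2}\theta_{m_3}\theta_{m_4}$, where
$m_1-m_2+m_3-m_4=0$. We may assume that $m_3\ne m_4$. Indeed, some
cycle has length at least $2$, so some factor $\alpha$ of $\Pi$ has
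weight $w\ne0$. By (\ref{comm}) and Lemma \ref{nu},
\[
\alpha^{(1)}\theta_{m_2}\theta_{m_3}=\theta_{m_2}\theta_{m_3}\alpha^{(1)}
=\alpha^{(1)}\theta_{m_2-w}\theta_{m_3-w}.
\]
Moving $\alpha^{(1)}$ past $\theta_{m_1}$ and back, we can thus lower
$m_2$ and $m_3$ by $w$ without changing the product.

Since $m_3\ne m_4$, Lemma \ref{nu} shows that $t_1$ fixes
$\theta_{m_3}\theta_{m_4}$. So we can shift $m_3$ and $m_4$ together
until $m_3=m_2+1$ and $m_4=m_1+1$. With $\sigma=(1\,2)$, the word
becomes
\[
\theta_{m_1}D\,\theta_{m_1+1}=\sigma(D)\,\theta_{m_1}\theta_{m_1+1}
=\sigma(D)D.
\]
For $\beta\in\HS_0$, Lemma \ref{slide} gives
$\beta^{(2)}D=\beta^{(1)}D$. Together with $(\id\otimes\tr)D=1$, this
shows that $D$ is the copairing, as in (\ref{copair}). Hence
multiplication sends both $D$ and $\sigma(D)$ to $e$. Applying the
same relation to the second tensor factor of $\sigma(D)$, we get
$\sigma(D)D=e^{(1)}D$. Its partial trace is $e$, so
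$\tr(xyz)=\tr(\Pi e)$.
\end{proof}

\begin{theorem}\label{ring}
For $k\ne1$ there are graded isomorphisms
\[
P_k(\xn)\cong\HS_k(\xn)\cong F_n^k.
\]
When $k,l,k+l\ne1$, they identify the wedge product, the cup product
and $*$ on classes of weights $k$ and $l$.
\end{theorem}

\begin{proof}
The first isomorphism is $\Phi$, and Proposition \ref{lift}(iii)
applies to it. By \cite{BKR, Ha}, the isospectral Hilbert scheme
defines a Fourier--Mukai equivalence
$D^b(\xn)\cong D^b([X^n/S_n])$. Conjugation by its kernel preserves
convolution and the Serre kernel, and hence the Hochschild--Serre
algebra \cite{Or, BFK}.

The diagonal of the stack is the equivariant sheaf $\bigoplus_gK_g$.
Its Serre kernel is $\bigoplus_gK_{\sS g}$; no sign enters the
linearization, because $2$-forms commute. Restricting equivariant
morphisms to the summand $\cO_\Delta$ gives
\begin{equation}\label{stack}
\HS_k([X^n/S_n])=\Big(\bigoplus_gA_{\sS^kg}\Big)^{S_n}.
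\end{equation}
An equivariant morphism is multiplication by its restriction, so
(\ref{stack}) respects products. Lemma \ref{sector} identifies the
right side with $F_n^k$.

Proposition \ref{three} with $y=1$ shows that the maps $I_\gamma$
carry the pairing in (\ref{star}) to (\ref{serre}). The general case
then shows that $xy$ and $x*y$ have the same pairing with every $z$.
So they are equal.
\end{proof}

\section{The Gerstenhaber bracket}

\subsection{Products on the bundle of top forms}
Let $W_J=Y(X^J)$. Let $\wt K_\gamma$ be the pull-back of $K_\gamma$
to the corresponding graph in $W_J\times W_J$, and put
\[
\wt A^J_\gamma=\Hom^*(\cO_\Delta,\wt K_\gamma)^{\Gm}.
\]
As before, $\wt A^J$ is an algebra on which $\Gamma_J$ acts, and
(\ref{comm}) holds. By (\ref{rho}) there is an equivariant algebra
map $\rho\colon\wt A^J\to A^J$.

If $J$ has one element, then $\wt A^J=\HH^*(Y)$. We identify this
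algebra with $\wt P$ by Theorem \ref{duflo}. The identification
preserves $\eps$, since the Todd class is pulled back from $X$. The
group $\Gamma_J$ acts trivially, since $\omega$ becomes trivial on
$Y$.

For $J\subset J'$, apply (\ref{rho}) to $x\boxtimes1$ and the
multiplication map $W_J\times W_{J'\setminus J}\to W_{J'}$. This
gives algebra maps $\wt A^J\to\wt A^{J'}$ which lift
$A^J\subset A^{J'}$ and have images fixed by
$\Gamma_{J'\setminus J}$. They send Euler vector fields to Euler
vector fields. Thus $\eps$ is invariant, and each $\wt A^J$ is an
$R$-algebra.

\begin{lemma}\label{wang}
If $\gamma$ is regular, then $\wt A_\gamma$ is free over $R$, and
$\rho$ identifies $\wt A_\gamma/\eps$ with $A_\gamma$.
\end{lemma}

\begin{proof}
Let $Q=W_J\times_{X^J}W_J\cong W_J\times\Gm$, with coordinate $u$ on
$\Gm$. Apply $\Hom^*(-,\wt K_\gamma)^{\Gm}$ to
\[
0\lra\cO_Q\xrightarrow{\ u-1\ }\cO_Q\lra\cO_\Delta\lra0.
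\]
The sheaf $\cO_Q$ is the pull-back of the diagonal of $X^J$. So
adjunction identifies $\Hom^*(\cO_Q,\wt K_\gamma)^{\Gm}$ with
$A_\gamma$, and the map from $\wt A_\gamma$ is $\rho$. The function
$u$ compares the two trivializations of
$\omega_{X^J}\boxtimes\omega_{X^J}^{-1}$ on $Q$. Hence it acts on
$A_\gamma$ as conjugation by $\sS^{\pm1}$, which is trivial by Lemma
\ref{sector}. We obtain
\[
0\lra A_\gamma[-1]\xrightarrow{\ \partial\ }\wt A_\gamma
\xrightarrow{\ \rho\ }A_\gamma\lra0.
\]
The map $\partial\rho$ is multiplication by the class of the
self-extension $\cO_Q/(u-1)^2$ of $\cO_\Delta$. That class is
$\pm\eps$, and the lemma follows.
\end{proof}

\begin{proposition}\label{Rring}
The formula defining $I_g$ gives $S_n$-equivariant $R$-linear
isomorphisms $\wt I_g\colon\wt F(g)\to\wt A_g$, which carry $*$ to
the product of $\wt A$.
\end{proposition}

\begin{proof}
A decorated transposition $\tau$ is regular, and $A_\tau$ vanishes in
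negative degrees. By Lemma \ref{wang}, $\theta_\tau$ has a unique
lift of degree $0$. By uniqueness, the lifts satisfy Proposition
\ref{theta}(1). So Lemma \ref{slide} holds in $\wt A$, and we can
define $\wt\theta_\gamma$ and $\wt I_\gamma$ as in \S\ref{cup}.

For regular $\gamma$, the map $\wt I_\gamma$ is a map of free
$R$-modules which reduces to $I_\gamma$. Hence it is bijective. In
particular $\wt A_{t^a}=\bigotimes_R\wt P_{a_i}$ when no $a_i$ is
$1$, and every $t_i$ acts trivially on this sector. Proposition
\ref{theta}(2) now holds for the lifts as well, because $\wt P_0$ is
$\CC$ in degree $0$.

These facts, (\ref{comm}), and the properties of $e$ in
\S\ref{model} are all that the proof of Proposition \ref{three}
uses. So that proposition holds over $R$, with the $R$-valued trace.
The pairings over $R$ are perfect, and we conclude as in Theorem
\ref{ring}.
\end{proof}

\subsection{Divergence-free classes}
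By Theorem \ref{duflo}, a polyvector class $\xi$ on $Y(V)$ is
divergence-free exactly when $B(\Phi(\xi)\cap\Omega)=0$. We check
this condition on the stack $[W/S_n]$, where $W=Y(X^n)$.

Let a finite group $G$ act on a smooth quasi-projective variety $Z$.
If $K$ is a line bundle $L$ on the graph of $g\in G$, restriction of
twisted Hochschild chains to the fixed locus gives a map
\[
\res\colon\HH_*(Z,K)\lra\HH_*(Z^g,L).
\]
For trivial $L$ we write $\HH_*(Z,g)$ for its source. We need two
known facts.

First, by Baranovsky's theorem \cite{Ba}, $\res$ induces an
isomorphism
\begin{equation}\label{baran}
\HH_*([Z/G])\cong\Big(\bigoplus_g\HH_*(Z^g)\Big)^G
\end{equation}
which commutes with $B$.

Second, let $g$ permute the factors of $Y^k$ cyclically. The twisted
Hochschild complex is then the Hochschild complex of $Y$ for a circle
divided into $k$ edges. Collapsing all edges but one gives an
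isomorphism $\mu\colon\HH_*(Y^k,g)\to\HH_*(Y)$. It is linear over
$\HH^*(Y)$, acting in the remaining factor. The map $\res$ is induced
by the $k$-fold covering of the circle. Hence $\res=\psi^k\mu$, where
$\psi^k$ is the Adams operation. Under HKR, $\psi^k$ acts on
$H^q(Y,\Omega^p)$ by $k^p$; see \cite[\S4.5]{Lo} and \cite{Mc}. In
particular $B\psi^k=k^{-1}\psi^kB$.

\begin{proposition}\label{closed}
Let $x=\wt I_g(\bigotimes\wt\alpha_c)$, where each $\wt\alpha_c$ is
divergence-free. Then $B\res(x\cap\Omega_W)=0$.
\end{proposition}

\begin{proof}
Number the cycles of $g$ from $1$ to $\ell$, and let
$k_1,\ldots,k_\ell$ be their lengths. The element $g$ acts trivially
on $\omega_{X^n}$ along its fixed locus $X^\ell$. So $W^g$ is a
$\Gm$-bundle over $X^\ell$. The multiplication map $f\colon Y^n\to W$
restricts to $f_g\colon Y^\ell\to W^g$, given on the fibres by
$s=\prod s_c^{k_c}$.

We first show that $f_g^*$ is injective on the weight $-1$ part of
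$\bigoplus H^q(W^g,\Omega^p)$. Call a form horizontal if it involves
no differential of a fibre coordinate. By Cartan's formula, the
horizontal forms of weight $-1$ on $W^g$ are the kernel and the image
of $\iota_\eps$, and they form a direct summand. The map $f_g^*$
identifies them with the horizontal forms of weight
$(-k_1,\ldots,-k_\ell)$ on $Y^\ell$. These also form a direct
summand, by Cartan's formula in each factor. So $f_g^*$ is injective
on horizontal classes. Now let $f_g^*\zeta=0$. The field $\eps$ lifts
to $Y^\ell$, so $f_g^*\iota_\eps\zeta=0$, and hence
$\iota_\eps\zeta=0$. Then $\zeta$ is horizontal, so $\zeta=0$.

It therefore suffices to show that $B$ kills
$f_g^*\res(x\cap\Omega_W)$. Put
$\eta=\wt\theta_{g^\circ}\cap\Omega_W$. If we disregard the shifts in
the kernels, $\wt\theta_{g^\circ}$ has cohomological degree
$2(n-\ell)$, and $\eta$ has homological degree $2\ell+1=\dim W^g$.
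Thus $\res\eta$ is a top form on $W^g$ of weight $-1$, with
coefficients in $\boxtimes_c\,\omega^{k_c-1}$. Such forms make up the
line $H^0(X^\ell,\cO)$. Since $f_g^*\,d\log s=\sum k_c\,d\log s_c$,
the class $f_g^*\res\eta$ is a multiple of
\[
\sum_ck_c\;\vartheta\otimes\cdots\otimes\Omega\otimes\cdots\otimes\vartheta,
\]
with $\Omega$ in the position $c$. Let $\psi=\bigotimes\psi^{k_c}$,
and let $\mu$ be the product of the collapsing maps at the points
$i_c$. The form $\vartheta$ has degree $2$ and $\Omega$ has degree
$3$. So $\mu f^*\eta=\psi^{-1}f_g^*\res\eta$ is a multiple of
\[
\eta'=\sum_c\vartheta\otimes\cdots\otimes\Omega\otimes\cdots\otimes\vartheta.
\]
By the projection formula for $f$ and the linearity of $\mu$, the
class $f_g^*\res(x\cap\Omega_W)$ is a multiple of
$\psi\big((\bigotimes\wt\alpha_c)\cap\eta'\big)$.

Put $\varphi_c=\wt\alpha_c\cap\Omega$ and $\chi_c=\eps\cap\varphi_c$.
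Then $B\varphi_c=0$, and $\varphi_c$ has weight $-k_c$. Hence
\[
B\chi_c=-k_c\varphi_c,\qquad
\wt\alpha_c\cap\vartheta=-(-1)^{|\alpha_c|}\chi_c.
\]
Let $B_c$ be $B$ acting in the position $c$, and let
$B'=\sum_ck_c^{-1}B_c$. The parity of $\chi_c$ is that of $\alpha_c$,
so
\begin{align*}
\big(\textstyle\bigotimes\wt\alpha_c\big)\cap\eta'
&=(-1)^{\ell-1}\sum_c(-1)^{|\alpha_1|+\cdots+|\alpha_{c-1}|}
\chi_1\otimes\cdots\otimes\varphi_c\otimes\cdots\otimes\chi_\ell\\
&=(-1)^{\ell}B'(\chi_1\otimes\cdots\otimes\chi_\ell).
\end{align*}
Since $B\psi=\psi B'$ and $B'^2=0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The canonical bundles of $\xn$ and $X^n$ are pulled back from the
same line bundle on the symmetric product $X^{(n)}$. So $Y(\xn)$ and
$W$ are pulled back from the same $\Gm$-bundle. The kernel of the
equivalence of \cite{BKR, Ha} lives on $\xn\times_{X^{(n)}}X^n$. Its
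base change defines a $\Gm$-equivariant functor
\[
D^b(Y(\xn))\lra D^b([W/S_n]).
\]
This is an equivalence, because locally over $X^{(n)}$ it is the
product of the original one with $\Gm$.

The equivalence identifies Hochschild cohomology and homology,
together with their weights, the cup and cap products, and the
operator $B$ (see \cite{Ke} for the last). It preserves $\eps$, which
is the class of the infinitesimal $\Gm$-action. The volume form of
$Y(\xn)$ spans the weight $-1$ part of $\HH_{2n+1}$, so it goes to a
nonzero multiple of $\Omega_W$.

Theorem \ref{duflo}, the analogue of (\ref{stack}) for $W$, and
Proposition \ref{Rring} now give isomorphisms of $R$-algebras
\[
\wt P_0(\xn)\cong\Big(\bigoplus_g\wt A_g\Big)^{S_n}\cong\wt F_n.
\]
Modulo $\eps$ we get a ring isomorphism $\HT^*(\xn)\cong F_n$. For
$x\in F_n$, Proposition \ref{closed} and (\ref{baran}) show that
$\wt x$ corresponds to a divergence-free class. By uniqueness, this
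class is the lift of Proposition \ref{lift}(i) for $V=\xn$. So
Proposition \ref{lift}(ii) is the asserted identity for the Schouten
bracket. Theorem \ref{duflo} for $\xn$ transfers both statements to
$\HH^*(\xn)$.
\end{proof}

\section{Generators and examples}

\subsection{Generators}
For $1\le k\le n$ and $\alpha\in P_{1-k}$, let $p_k(\alpha)\in F_n$
be the sum, over all $k$-cycles, of the tensor with $\alpha$ on the
cycle and $1$ at every other point. For $k=1$ we sum over the $n$
points.

\begin{corollary}
The classes $p_k(\alpha)$ generate the ring $\HH^*(\xn)$.
\end{corollary}

\begin{proof}
The support of a tensor in $F(g)$ is the complement of the set of
fixed points carrying the class $1$. Filter $F_n$ by the size of the
support. By (\ref{star}), the support of a product lies in the union
of the supports. So for $\sum k_i\le n$, the product
$p_{k_1}(\alpha_1)\cdots p_{k_\ell}(\alpha_\ell)$ is the sum over
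disjoint cycles, up to terms with support smaller than $\sum k_i$.
The sums over disjoint cycles span $F_n$, and induction on the
filtration finishes the proof.
\end{proof}

\subsection{Two classes of surfaces}
If $\omega$ is trivial, a symplectic form identifies every $P_a$ with
$H^*(X,\CC)$ and $\HT^*(\xn)$ with $H^*(\xn,\CC)$. Theorem
\ref{main}(1) then reduces to the theorem of Lehn and Sorger with
complex coefficients.

Now let $X$ be a toric del Pezzo surface, for instance
$\mathbb P^2$. By Bott vanishing, $P_a$ is concentrated in $H^0$ for
$a\le0$. By duality it is concentrated in $H^2$ for $a\ge2$, and the
same holds for $\wt P_a$. So an orbit contributes zero to
(\ref{star}) unless it has genus $0$ and is a single cycle of $gh$.
Let $l(g)$ be the least number of transpositions with product $g$.

\begin{corollary}
For a toric del Pezzo surface, the product
$\wt F(g)\otimes\wt F(h)\to\wt F(gh)$ vanishes unless
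$l(gh)=l(g)+l(h)$. In that case it multiplies the polyvector fields
lying in each cycle of $gh$.
\end{corollary}

For example, let $f\in H^0(X,\omega^{-1})$ and $n\ge2$. An $n$-cycle
has $n^{n-2}$ minimal factorizations. So the class
$p_2(f)\in\HH^2(\xn)$ satisfies
\[
p_2(f)^{n-1}=n^{n-2}\,p_n(f^{n-1}),\qquad p_2(f)^n=0.
\]

\begin{remark}
Our isomorphisms preserve the total degree; we make no claim about
the bigrading by $(p,q)$. Theorem \ref{ring} also leaves out $k=1$,
where Lemma \ref{nu} can fail. So the action of $\HH^*(\xn)$ on
Hochschild homology is not determined here.
\end{remark}

\end{document}
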